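\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\F{\mathbb{F}}\def\T{\mathbb{T}}\def\D{\mathbb{D}}
\def\cO{\mathcal{O}}\def\cM{\mathcal{M}}\def\cE{\mathcal{E}}\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}\def\cT{\mathcal{T}}\def\cC{\mathcal{C}}\def\cK{\mathcal{K}}
\def\Sch{\mathrm{Sch}}\def\Web{\mathrm{Web}}\def\Tilt{\mathrm{Tilt}}
\def\Kt{K^{\mathrm{top}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\gr}{gr}

\title[Representation theory over $K$-theory]{Representation theory of $GL_N$ over connective $K$-theory and the quantum group}
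\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the integral representation theory of $GL_N$ to connective complex $K$-theory $ku$, at all primes. The lift is $E_4$-monoidal. It has a circle action whose homotopy fixed points recover the quantum group, with $q$ the Hopf line bundle. For $N\geq 2$, we prove that there is no $E_5$-monoidal lift, and that every $E_4$-monoidal lift has a non-zero infinitesimal braiding. Among reductive groups with simply connected derived group, only simply laced ones can have such a lift. As an application, the Jones polynomial and its $sl_N$ analogues are restrictions of equivariant $K$-theory classes on the space of long knots in $\R^5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main result of this paper is that the tensor category of representations of $GL_N$ lifts from the integers to connective complex $K$-theory $ku$, and that the lift contains the quantum group. Our starting point is the work of Hu, Kriz and Somberg \cite{hks}, who developed representation theory over the sphere spectrum in order to refine $sl_k$ link invariants. They point out two restrictions of their theory: it needs a large prime, and it does not see the quantum group. Behind both lies a general question. How much of the representation theory of a reductive group exists over a ring spectrum, and where in stable homotopy theory is the parameter $q$?

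We answer this question for $GL_N$ over $ku$. A \emph{lift} of a split reductive group $G$ is a $ku$-linear category whose mapping spectra are free $ku$-modules, and whose homotopy category is the tensor category of tilting modules of $G$ over $\Z$ (Definition \ref{dlift}). Tilting modules generate the derived category of representations, so this is a flat lift of the whole theory, including its modular part. In Theorem \ref{tmain}, we construct an $E_4$-monoidal lift of $GL_N$. Representations can thus be multiplied along configurations of points in $\R^4=\C\times\R^2$. The circle $\T$ acts on the lift, covering the rotation of $\C$. The homotopy fixed points are therefore $E_2$-monoidal, and their homotopy category is a braided category over
$$ku^0(\C P^\infty)=\Z[[q-1]],$$
where $q$ is the Hopf line bundle. On tensor products of exterior powers, this braided category is that of quantum $GL_N$.

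The number $4$ is optimal, and the deformation is forced. In any $E_4$-monoidal lift, the $3$-sphere of products of two objects determines an infinitesimal braiding, that is, an invariant element of $\mathfrak g\otimes\mathfrak g$. Theorem \ref{tlevel} says that when the derived group of $G$ is simply connected, the level of this element at every simple root is an integer prime to $6$. Hence $GL_N$ has no $E_5$-monoidal lift for $N\geq2$, and groups of types $B$, $C$, $F$, $G$ with simply connected derived group have no $E_4$-monoidal lift.

There is also a consequence for knots. Classical long knots are the $\T$-fixed points of the connected space of long knots in $\R^5=\C\times\R^3$. Using the tangle hypothesis of Ayala and Francis \cite{af}, we construct a Borel equivariant $ku$-class on this space whose restriction to each classical knot is its $sl_N$ polynomial (Theorem \ref{tknot}). Whether the Jones polynomial has an interpretation in $K$-theory was asked by Willerton \cite{willerton}.

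Some limitations should be stated. We do not construct lifts in types $D$ and $E$, and we do not prove uniqueness. Since we use homotopy fixed points, we obtain the quantum group completed at $q=1$. Also, what we lift is the tensor category itself; we do not construct a link homotopy type.

The earlier results on flat lifts of $GL_N$ that we know are obstructions coming from power operations. These are due to Devalapurkar \cite{dev} and to Szafarczyk \cite{sza}, who shows that the group scheme $GL_N$, $N>1$, does not lift to the sphere. Theorem \ref{tlevel} is in the same spirit, but shows that a non-zero infinitesimal braiding is needed to remove the obstruction. The closest positive result is the $E_2$-monoidal structure on complexes of Soergel bimodules of Liu, Mazel-Gee, Reutter, Stroppel and Wedrich \cite{lmrsw}; see also \cite{liu,dw}. The Hopf bundle plays the role of $q$ in work of Devalapurkar, Raksit and Wagner on $q$-de Rham cohomology (see \cite{dev,wagner}). Atiyah and Bielawski \cite{ab} speculated on a relation between Hecke algebras and equivariant $K$-theory over configuration spaces. Finally, our results resemble Witten's account \cite{witten} of the Jones polynomial by a six-dimensional field theory, which exists only in types $ADE$, and in which $q$ records the rotation of a transverse plane.

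Our construction takes the topological $K$-theory of singular Soergel bimodules \cite{soergel,will}. Their polynomial variables range over a disc, and this disc supplies two of the four directions. The idea that strands with different values of a complex parameter can pass through each other is familiar from deformed link homology \cite{gh}. A third direction is juxtaposition. For the fourth, one would expect Rouquier complexes, but it would be hard to make them coherently compatible with the discs. We use instead modules with a filtration of the kind studied by Soergel, Fiebig \cite{fiebig} and Williamson. These form ordinary additive categories, and they are closed under tensor product, so coherence is automatic. The resulting multi-variable morphisms become representable after we pass to $K$-theory, and this gives the monoidal structure.

Section \ref{smod} introduces the filtered modules. In Section \ref{sschur}, we compute their $K$-theory and construct the $E_4$-structure. Section \ref{sgl} proves the main theorem, Section \ref{sknot} treats knots, and Section \ref{sobs} proves the obstructions.

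\section{Holomorphic Soergel modules}\label{smod}

\subsection{Basic setup}

A \emph{word} is a finite sequence $X=(k_1,\dots,k_r)$ of non-negative integers, of \emph{weight} $|X|=n=\sum k_i$. It divides $n$ variables into \emph{blocks}. Put $\Sigma_X=\prod\Sigma_{k_i}$ and $R^X=\C[x_1,\dots,x_n]^{\Sigma_X}$, with the variables in degree $1$.

Let $\D\subset\C$ be the open unit disc, and let $U$ be a product of simplices. Denote by $\cO_U(X)$ the ring of continuous $\Sigma_X$-invariant functions on $U\times\D^n$ which are holomorphic along $\D^n$. For $n=0$, this is $C(U)$.

\begin{lemma}\label{lan}
The ring $\cO_U(X)$ is flat over $R^X$. If $Y$ refines $X$, then $\cO_U(Y)=\cO_U(X)\otimes_{R^X}R^Y$. An element of $\cO_U(1^n)$ which vanishes where $x_a=x_b$ is divisible by $x_a-x_b$.
\end{lemma}

\begin{proof}
The last statement follows from Cauchy's formula. Thus divided differences preserve $\cO_U(1^n)$. Let $\partial$ be the divided difference operator of the longest element of $\Sigma_X$, and let $b_i$, $b_i^*$ be bases of the polynomial ring over $R^X$ which are dual with respect to $\partial$. The identity $f=\sum\partial(fb_i^*)b_i$ involves only the values of $f$ on an orbit, so it holds in $\cO_U(1^n)$. Hence the $b_i$ are a basis of $\cO_U(1^n)$ over $\cO_U(X)$. Taking $\Sigma_Y$-invariants gives the second statement.

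An exact sequence of finite free modules over the polynomial ring stays exact as a sequence of analytic sheaves, and hence on sections over $\D^n$, by Cartan's Theorem B. The functor $C(U,-)$ preserves its exactness, since a surjection of Fr\'echet spaces has a continuous section. So $\cO_U(1^n)$ is flat over the polynomial ring, and its summand $\cO_U(X)$ is flat over $R^X$.
\end{proof}

A \emph{merge} is restriction of scalars from $R^Y$ to $R^Z$, where $Z$ is obtained from $Y$ by joining two neighboring blocks. A \emph{split} is the corresponding extension of scalars. A \emph{Bott--Samelson bimodule} from $X$ to $Y$ is an $(R^X,R^Y)$-bimodule obtained from $R^X$ by a sequence of merges and splits. \emph{Singular Soergel bimodules} are summands of finite sums of shifts of these. We use the following known facts; see \cite[Theorems 1--3]{will}.

\begin{theorem}[Soergel, Williamson]\label{tsw}
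Up to shift, the indecomposable singular Soergel bimodules $B_p$ from $X$ to $Y$ are indexed by $p\in\Sigma_X\backslash\Sigma_n/\Sigma_Y$. The bimodule $B_p$ is generically of rank one on the graph of $p$, and is otherwise supported on the graphs of smaller double cosets. For suitable shifts by half-integers, the algebra $\End(\bigoplus_pB_p)$ is non-negatively graded, and its degree $0$ part is spanned by the identity maps of the $B_p$.
\end{theorem}

For the last statement, extend scalars on both sides to the polynomial ring. This is faithful, and takes $B_p$ to the indecomposable Soergel bimodule of the longest element of $p$. For those bimodules, the statement follows from Soergel's Hom formula and his character formula for Weyl groups \cite{soergel}.

\subsection{Grids and composition}

A \emph{grid} $g$ over $U$ consists of a finite set $\mathsf A$, finite linearly ordered sets $\mathsf B$, $\mathsf C$, and injective complex affine maps $e_\alpha:\D\to\D$, $\alpha\in\mathsf A$, which have disjoint images and depend continuously on a point of $U$. In other words, it is a family of operations of the framed little discs operad $fE_2$, together with two operations of the associative operad. Its \emph{cells} are the elements of $\mathsf A\times\mathsf B\times\mathsf C$, and its \emph{columns} are the elements of $\mathsf A\times\mathsf B$. For columns $c=(\alpha,i)$, $c'=(\alpha',i')$, we write $c<c'$ if $\alpha=\alpha'$ and $i<i'$.

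Label each cell by a word. Write $X$ for the collection of all labels, $n$ for its total weight, and $X^c$ for the concatenation of the labels in the column $c$, in the order of $\mathsf C$. Put $A=\cO_U(X)$. The \emph{position} of a variable $x_a$ in the column $(\alpha,i)$ is $z_a=e_\alpha(x_a)$.

For a word $Y$ of weight $n$, let $\cM(g;X,Y)$ be the category of $A\otimes R^Y$-modules which are finitely generated and projective over $A$, and on which every fully symmetric polynomial $f\in R^Y$ acts as $f(z_1,\dots,z_n)\in A$. If $|Y|\neq n$, the category is zero.

Grids are composed by composing in each of the three operads. Let $M_t\in\cM(g_t;X_t,Y_t)$ be modules for the inner grids, indexed by the cells $t$ of an outer grid $g$, and let $N\in\cM(g;Y,Z)$, where $Y=(Y_t)$. Put $X=(X_t)$. The \emph{external product} $\boxtimes M_t$ is the tensor product of the $M_t$, with scalars extended to $\cO_U(X)$. Holomorphic functions which are symmetric in the variables of each $Y_t$ act on it by substituting positions. By Lemma \ref{lan}, it is therefore an $\cO_U(Y)$-module. Define
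\begin{equation}\label{ecomp}
N\circ(M_t)=(\boxtimes M_t)\otimes_{\cO_U(Y)}N.
\end{equation}
This is a module for the composite grid, with target $Z$. The operation is exact in each variable. It is associative, unital and compatible with pullback in $U$, up to the canonical isomorphisms of tensor products.

\subsection{Sheets, types and standard modules}

Let $\delta=\prod_{a<b}(z_a-z_b)^2$, and let $\rho$ be the product of the factors for which $a,b$ lie in different columns. Factors involving two different discs are units. Put $\tilde A=\cO_U(1^n)$ and $\tilde M=\tilde A\otimes_AM$.

An \emph{assignment} $w\in\Sigma_n/\Sigma_Y$ distributes the variables among the blocks of $Y$. It defines a homomorphism $\chi_w:R^Y\to\C[z_1,\dots,z_n]$. For $M\in\cM(g;X,Y)$, the module $\tilde M[\delta^{-1}]$ is the direct sum of \emph{sheets}, on which $R^Y$ acts through the various $\chi_w$. A $\Sigma_X$-equivariant family $(\phi_w)$ of elements of $\tilde A$ therefore acts naturally on $M[\delta^{-1}]\supseteq M$.

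The \emph{type} of $w$ is the matrix $m$, where $m_{cl}$ is the number of variables of the column $c$ which are assigned to the $l$th block of $Y$. Its rows $m^c$ are words. An \emph{exchange} $m\to m'$ decreases $m_{cl}$ and $m_{c'l'}$ by one, and increases $m_{cl'}$ and $m_{c'l}$ by one, for some $c<c'$ and $l<l'$. A total order on types is \emph{admissible} if $m\to m'$ implies $m<m'$. Such orders exist, since an exchange decreases $\sum i\,l\,m_{(\alpha,i),l}$.

\begin{lemma}\label{lhart}
The module $M[\rho^{-1}]$ is the direct sum of its parts of each type. If no two types occurring in $M$ are related by an exchange, then every equivariant family which preserves $M[\rho^{-1}]$ preserves $M$.
\end{lemma}

\begin{proof}
Extend $\chi_w$ linearly to $\C[z]\otimes R^Y$. Since $\tilde M$ has no $\delta$-torsion, it is annihilated by the intersection of the kernels of those $\chi_w$ which occur in it. At a point with $\rho\neq0$, the maps $\chi_w$, $\chi_{w'}$ can agree only if $w$, $w'$ have the same type. The Nullstellensatz and the Chinese remainder theorem give the first statement.

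Let $a,b$ lie in different columns of one disc, and put $\delta_{ab}=\delta/(z_a-z_b)^2$. At a point with $\delta_{ab}\neq0$, the maps $\chi_w$, $\chi_{w'}$ for $w\neq w'$ can agree only if $w'=w\circ(a\,b)$. In that case their types are related by an exchange. So under our hypothesis, $\tilde M[\delta_{ab}^{-1}]$ is a direct sum over assignments, and every family preserves it. Finally,
$$\tilde A=\tilde A[\rho^{-1}]\cap\bigcap_{a,b}\tilde A[\delta_{ab}^{-1}]$$
by the last statement of Lemma \ref{lan}, and the same holds for the projective module $\tilde M$.
\end{proof}

Fix a type $m$. Choose a Bott--Samelson bimodule $B_c$ from $X^c$ to $m^c$ for each column, and put $B=\bigotimes B_c$. We make $A\otimes_{R^X}B$ an object of $\cM(g;X,Y)$ as follows: for the $l$th block of $Y$, substitute the union over $c=(\alpha,i)$ of the images under $e_\alpha$ of the variables in the $l$th block of $m^c$. We call this a \emph{standard module} of type $m$. All its sheets have type $m$. Let $\cS_m$ be the category of summands of finite sums of such modules.

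The bimodule $B$ is a finitely generated module over the ring
$$C_m=\bigotimes_c\big(R^{X^c}\otimes_{R^{(|X^c|)}}R^{m^c}\big).$$
This ring acts on standard modules through equivariant families, so all morphisms in $\cS_m$ are $C_m$-linear. By flatness,
\begin{equation}\label{ehom}
\Hom(A\otimes_{R^X}B,A\otimes_{R^X}B')=A\otimes_{R^X}\Hom_{C_m}(B,B').
\end{equation}

\begin{lemma}\label{lsplit}
Let $0\to P\to Q\to P'\to0$ be exact, with $P\in\cS_m$ and $P'\in\cS_{m'}$. The sequence splits in each of the following cases:
\begin{enumerate}
\item $m\neq m'$, and the two types are not related by an exchange;
\item $m=m'$, and the sequence splits after inverting $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), apply Lemma \ref{lhart} to the projection onto the sheets of type $m$.

In case (2), $C_m$ preserves $Q[\rho^{-1}]$, so it preserves $Q$ by Lemma \ref{lhart}. The sequence thus defines a class in $\Ext^1_{A\otimes_{R^X}C_m}(P',P)$ which is killed by a power of $\rho$. Up to a unit, $\rho$ is the product $\rho_0$ of the $(x_a-x_b)^2$ over pairs in different columns of one disc. By flatness, it suffices to show that $\rho_0$ is not a zero divisor on the finitely generated $R^X$-module $\Ext^1_{C_m}(B',B)$.

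A complex vector group acts on $C_m$, $B$ and $B'$ by translating the variables of each column by a separate constant. It permutes the finitely many associated primes of the Ext module. Being divisible, it fixes each of them. But any point can be moved off the locus $\rho_0=0$ by such a translation, so no associated prime contains $\rho_0$.
\end{proof}

\subsection{Flags}

\begin{definition}
A \emph{flag} of $M\in\cM(g;X,Y)$ is a finite increasing filtration with successive quotients $Q_k\in\cS_{m_k}$, such that
\begin{enumerate}
\item[(F1)] $m_k\to m_{k'}$ implies $k<k'$;
\item[(F2)] the filtration splits after inverting $\rho$.
\end{enumerate}
Let $\cE(g;X,Y)$ be the full subcategory of modules which admit a flag.
\end{definition}

If the $m_k$ are distinct, (F2) is automatic by Lemma \ref{lhart}.

\begin{lemma}\label{lcan}
Fix an admissible order, and let $M_{\leq m}\subseteq M$ consist of the elements supported on sheets of types $\leq m$. Then $M$ admits a flag if and only if $\gr_mM=M_{\leq m}/M_{<m}$ lies in $\cS_m$ for every $m$.
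\end{lemma}

\begin{proof}
The condition is clearly sufficient. Conversely, suppose that $m_k>m_{k+1}$ in a flag. Admissibility excludes $m_k\to m_{k+1}$, and (F1) excludes $m_{k+1}\to m_k$. By Lemma \ref{lsplit}(1), we may interchange these two quotients, and the result is again a flag. We may therefore assume that the $m_k$ increase weakly. By Lemma \ref{lsplit}(2), we may then combine the quotients of equal type. Since the quotients have no $\delta$-torsion, the filtration is now $M_{\leq m}$.
\end{proof}

We call this filtration the \emph{canonical flag} for the given order. It is functorial, so $\cE(g;X,Y)$ is closed under sums and summands. It also commutes with pullback in $U$.

\begin{proposition}\label{pclosed}
The composition \eqref{ecomp} preserves the categories $\cE$.
\end{proposition}

\begin{proof}
We start from canonical flags throughout.

\emph{Step 1: juxtaposition.} Let $M_1,\dots,M_r$ be modules with flags, for grids which have the same discs and columns, and with targets $Y_1,\dots,Y_r$. Regard their external product as having these same columns, with concatenated column words and with target $Y_1\cdots Y_r$. Filter it lexicographically. The quotients lie in the categories $\cS_m$, for distinct types $m$ obtained by juxtaposing types of the factors. For all these types, the number of variables of a given column assigned to a given $Y_j$ is the same. So an exchange between two of them takes place within one $Y_j$, and (F1) holds.

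\emph{Step 2: merges.} Let $Z$ be obtained from $Y$ by a merge. A type $m$ for $Y$ gives a type $\bar m$ for $Z$, and
\begin{equation}\label{emono}
m\to m'\quad\text{implies}\quad\bar m=\bar m'\ \text{ or }\ \bar m\to\bar m'.
\end{equation}
Restriction to $R^Z$ takes $\cS_m$ to $\cS_{\bar m}$, since it performs a merge in each column. By \eqref{emono}, we can choose admissible orders for which $m\mapsto\bar m$ is weakly increasing. The canonical flag of $M$ is then a flag of its restriction.

\emph{Step 3: splits.} Suppose that the $l$th block of $Y$, of size $k$, is split into $(d,k-d)$. Let $P\in\cS_m$, and put $k_c=m_{cl}$. Extend the order on columns to a total order. Using positions as variables, the split of $P$ is its tensor product over $\bigotimes_cR^{(k_c)}$ with
$$\Big(\bigotimes_cR^{(k_c)}\Big)\otimes_{R^{(k)}}R^{(d,k-d)}=H^*_L(Gr(d,k);\C),\qquad L=\prod_cGL_{k_c}.$$
The orbits in the Grassmannian of the block upper triangular group with Levi factor $L$ are indexed by decompositions $d=\sum d_c$. Each is an $L$-equivariant affine bundle over $\prod Gr(d_c,k_c)$, so its equivariant cohomology is even. Enumerate the orbits so that every initial union is closed. The equivariant Borel--Moore homology of these unions filters the module above, with quotients $\bigotimes_cR^{(d_c,k_c-d_c)}$.

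These quotients are free over $\bigotimes_cR^{(k_c)}$. We obtain a filtration of the split of $P$, whose quotients arise from $P$ by a split in each column, and have distinct types. An exchange between two of these types decreases some $d_c$ and increases a later $d_{c'}$. The first orbit is then in the closure of the second, so (F1) holds. For a general module, apply this to each quotient of its canonical flag, and use \eqref{emono}.

\emph{Step 4: composition.} Let $N$ be standard of type $m$, given by bimodules $B_c$. Then $N\circ(M_t)$ is the external product, over the outer columns $c$, of the modules
$$\big(\boxtimes_{t\in c}M_t\big)\otimes_{R^{Y^c}}B_c.$$
The inner grids in one outer column have the same discs and columns, so these modules have flags by Steps 1--3. Filter their external product lexicographically. The quotients lie in the categories $\cS$ of the composite grid. Their types are distinct, and each gives $m$ when we add the rows belonging to each outer column. An exchange between two of them therefore takes place within one outer column, and (F1) holds.

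The same conclusion follows for every $N\in\cS_m$, by passing to sums and summands. For general $N$, filter the composite by the canonical flag of $N$, and refine by the canonical flags of the quotients, omitting zero steps. An exchange of types for the composite grid induces either an equality, or an exchange in the same direction, of types for the outer grid. Hence this is a flag.
\end{proof}

\section{The Schur category over $ku$}\label{sschur}

\subsection{Topological $K$-theory}

The \emph{Schur category} $\Sch$ has words as objects. For words of the same weight $n$,
$$\Sch(X,Y)=\Hom_{\Sigma_n}(\Z[\Sigma_n/\Sigma_X],\Z[\Sigma_n/\Sigma_Y]),$$
and other morphism groups are zero. It is symmetric monoidal under induction, which concatenates words. We identify $\Sch(X,Y)$ with the group of $\Sigma_X$-invariant integer functions on assignments. The ranks of the sheets of a module $M$ form such a function $\operatorname{rk}M$. These ranks are well defined, since the locus $\delta\neq0$ is connected.

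Let $K$ denote direct sum $K$-theory of additive categories. It takes multi-additive functors to pairings of spectra, coherently with composition \cite{em,ggn}. Define
$$\Kt\cE(g;X,Y)=|K\cE(g\times\Delta^\bullet;X,Y)|,$$
where $g\times\Delta^k$ is the pullback of $g$ to $U\times\Delta^k$, and define $\Kt\cS_m$ in the same way. These are modules over $|K(C(\Delta^\bullet))|=ku$. As usual for the singular construction, a natural additive functor to families over $[0,1]$ induces a homotopy between the maps given by its two ends. A \emph{finite free} $ku$-module will mean a finite sum of unshifted copies of $ku$.

\begin{proposition}\label{pk}
The $ku$-module $\Kt\cE(g;X,Y)$ is finite free, and pullback along any map of parameter spaces induces an equivalence on it. The map
$$\operatorname{rk}:\pi_0\Kt\cE(g;X,Y)\to\Sch\Big(\bigotimes_tX_t,Y\Big)$$
is an isomorphism, and takes \eqref{ecomp} to composition in $\Sch$.
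\end{proposition}

\begin{proof}
Let $M_1\subseteq M_2\subseteq\cdots$ be the canonical flag of $M$. The Rees module $\sum_k\tau^kM_k[\tau]\subseteq M[\tau]$ has a filtration with quotients $(M_k/M_{k-1})[\tau]$. Extending scalars, we get a module with a flag over $U\times[0,1]$. It restricts to $M$ at $\tau=1$, and to $\bigoplus\gr_mM$ at $\tau=0$. Hence $\gr$ and direct sum are inverse equivalences
$$\Kt\cE(g;X,Y)\simeq\bigoplus_m\Kt\cS_m.$$

Let $E$ be the tensor product, over the columns $c$, of the algebras of Theorem \ref{tsw} for the pairs $(X^c,m^c)$. By \eqref{ehom}, $\cS_m$ is the category of finitely generated projective modules over $A\otimes_{R^X}E$. The formula
$$f(u,x)\otimes h\mapsto f(u,\tau x)\otimes\tau^{\deg h}h,\qquad\tau\in[0,1],$$
is a deformation retraction of this algebra onto $C(U)\otimes E_0$. Thus $\Kt\cS_m$ is free on the classes of the modules $A\otimes_{R^X}\bigotimes_cB_{p_c}$. Pullback preserves this basis.

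A type $m$ together with a double coset $p_c$ for each column is the same thing as an element of $\Sigma_X\backslash\Sigma_n/\Sigma_Y$. By Theorem \ref{tsw}, $\operatorname{rk}$ is therefore unitriangular in our basis. Finally, at a point where all positions are distinct, the fiber of \eqref{ecomp} is the sum, over the intermediate assignments, of tensor products of fibers. This is the matrix multiplication which defines $\Sch$.
\end{proof}

\subsection{The $E_4$-structure}

We use the language of \cite{ha}. Let $\cK$ be the symmetric monoidal $\infty$-category of finite free $ku$-modules. A \emph{$ku$-linear category} is a $\cK$-module in additive $\infty$-categories. By an \emph{equivariant $E_4$-algebra}, we mean an $fE_2$-algebra in $E_2$-algebras. By Dunn additivity, this is an $E_4$-algebra with an action of $\T$ covering the rotation of the first factor of $\R^4=\C\times\R^2$. We write $h\cC$ for the homotopy category of $\cC$.

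\begin{theorem}\label{tschur}
There is an equivariant $E_4$-monoidal $ku$-linear category $\cP$ whose mapping spectra are finite free, and for which $h\cP$ is the additive envelope of $\Sch$, as a symmetric monoidal category.
\end{theorem}

\begin{proof}
Consider the product of categories of operators
$$I=fE_2^\otimes\times\mathrm{Ass}^\otimes\times\mathrm{Ass}^\otimes.$$
An object is a triple of finite sets, and we call the elements of their product its cells. A $U$-family $f$ of morphisms determines a grid $g_{f,t}$ over $U$ for each cell $t$ of the target. The cells of these grids form disjoint subsets of the cells of the source.

We define an $\infty$-category $\cP^\otimes$ over $I$. An object is an object of $I$ with each cell labelled by a finite formal sum of words. When labels are formal sums, $\cE$ will denote the product of the categories $\cE$ over all choices of summands. Such arrays are composed like matrices. The mapping space from $(X_s)$ to $(Y_t)$ is the realization of
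\begin{equation}\label{emap}
[k]\mapsto\coprod_f\prod_t\Omega^\infty\Kt\cE(g_{f,t};(X_s)_{s\mapsto t},Y_t),
\end{equation}
where $f$ runs through the $\Delta^k$-families of morphisms in $I$. By Proposition \ref{pclosed}, composition in each target cell is a multi-additive functor of the categories $\cE$, and no factor is used twice. So the multiplicativity of $K$ defines a coherently associative and unital composition on the spaces \eqref{emap}.

By Proposition \ref{pk}, every simplicial operator in \eqref{emap} is an equivalence on each summand. The homotopy fiber of the mapping space over a morphism $f$ of $I$ is therefore the summand indexed by $f$.

We claim that $\cP^\otimes\to I$ is a cocartesian fibration. Given $f$ and $(X_s)$, put $Y_t=\bigotimes_{s\mapsto t}X_s$. Choose a morphism over $f$ whose rank is the identity of $Y_t$ for each $t$. Let $f'$ be a morphism of $I$ composable with $f$. Precomposition with our morphism maps the fiber over $f'$ to the fiber over $f'f$. This map is $\Omega^\infty$ of a $ku$-linear map between finite free modules. It is an isomorphism on $\pi_0$ by Proposition \ref{pk}, and hence an equivalence. This proves the claim.

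Let $\cP$ be the fiber over the object with one cell. The fiber over any object is the product of copies of $\cP$ indexed by its cells, and inert morphisms induce the projections. The associated functor on $I$ thus satisfies the Segal condition in each of its three variables. This makes $\cP$ an equivariant $E_4$-monoidal category. Proposition \ref{pk} identifies $h\cP$ and the mapping spectra. In particular, $\cP$ is additive, and its products are additive in each variable.

To obtain the $ku$-linear structure, repeat the construction with a fourth factor, the operad of an associative algebra and a left module. Allow only sums of empty words in the cells of algebra color, and ignore those cells when forming $\cE$. In weight zero, $\cE$ is the category of finitely generated projective $C(U)$-modules for every grid, so the weight zero part is $\cK$ with its symmetric monoidal structure. We find that $\cP$ is a $\cK$-module in equivariant $E_4$-monoidal additive categories. The bar construction $\cK\otimes_\cK\cP\simeq\cP$ is then an equivariant $E_4$-algebra in $\cK$-modules.
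\end{proof}

\subsection{Homotopy fixed points}

Let $\Sch_q$ be the monoidal category whose morphism groups are the split Grothendieck groups of $\Z$-graded singular Soergel bimodules. It is linear over $\Z[q^{\pm1}]$, where $q$ raises degrees by one. By \cite[Theorem 2]{will}, adjoining $v=q^{1/2}$ gives the quantum Schur category, with Hecke parameter $v$. Let $b\in\Sch_q((1,1),(1,1))$ be the class of
$$B=\C[x_1,x_2]\otimes_{R^{(2)}}\C[y_1,y_2].$$

\begin{proposition}\label{pfix}
Every word is canonically an object of $\cP^{h\T}$. The full subcategory of $h(\cP^{h\T})$ on the words is $\Sch_q\otimes_{\Z[q^{\pm1}]}\Z[[q-1]]$, as a monoidal category. Its braiding on $(1)\otimes(1)$ is $b-q$.
\end{proposition}

\begin{proof}
Consider grids with a single disc, embedded by a rotation $u\in\T$. Let $M$ be a graded $(R^X,R^Y)$-bimodule such that $A\otimes_{R^X}M$ has a flag when $u=1$. Multiplying the action of the variables of $Y$ by $u$ gives a module $M_u$ with a flag for the rotation $u$. The formula $m\otimes n\mapsto u^{\deg n}m\otimes n$ defines isomorphisms
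$$N_{u'}\circ((M_t)_u)\cong(N\circ(M_t))_{u'u}.$$
They are associative, and make sense in families. Applied to identity bimodules, they make words into homotopy fixed objects. Applied to any $M$, they give a homotopy fixed multi-variable morphism $[M]$, compatibly with composition. In weight zero, a line of degree one gives the standard character of $\T$, whose class is $q\in ku^0(B\T)$.

We obtain a $\Z[q^{\pm1}]$-linear monoidal functor from $\Sch_q$ to $h(\cP^{h\T})$, where the product $\otimes$ is taken along $\mathsf C$. The fixed classes $[B_p]$ form a $ku$-basis of the mapping spectrum. This spectrum is therefore a sum of copies of $ku$ with trivial action. So the $[B_p]$ are a $\Z[[q-1]]$-basis of $\pi_0$ of its homotopy fixed points, as claimed.

Let $\odot$ be the product along $\mathsf B$, and let $V_1=V_2=(1)$. The braiding $\sigma$ is the Eckmann--Hilton composite
$$V_1\otimes V_2\cong V_1\odot V_2\cong V_2\otimes V_1.$$
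The two isomorphisms come from placing $V_1,V_2$ on the diagonal, or the antidiagonal, of a $2\times2$ grid. A morphism out of $V_1\odot V_2$ is a multi-variable morphism with two columns, whose variables we call $x_1,x_2$. In these terms, the isomorphisms from $V_1\odot V_2$ to the two ends are $[R_e]$ and $[R_s]$. Here both bimodules are $\C[x_1,x_2]$, with $(y_1,y_2)$ acting as $(x_1,x_2)$ on $R_e$ and as $(x_2,x_1)$ on $R_s$. Thus $\sigma[R_e]=[R_s]$.

Now regard $B$ as having two columns, so that $[B]=b[R_e]$. The element $y_1-x_2$ generates a copy of $R_e$ shifted by one, with quotient $R_s$. This is a flag, and its Rees family is graded. Hence $b[R_e]=q[R_e]+[R_s]$, and $\sigma=b-q$.
\end{proof}

\section{Representations of $GL_N$ over $ku$. The quantum group}\label{sgl}

For a split reductive group $G$ over $\Z$, let $\Tilt(G)$ be the category of representations on finite free abelian groups which have both a Weyl filtration and a good filtration \cite[II.E]{jantzen}. It is a rigid symmetric monoidal category. Its bounded homotopy category is the bounded derived category of finitely generated representations.

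\begin{definition}\label{dlift}
For $n\geq3$, an \emph{$E_n$-lift} of $G$ is an $E_n$-monoidal $ku$-linear category $\cT$ with finite free mapping spectra, together with a symmetric monoidal equivalence $h\cT\simeq\Tilt(G)$.
\end{definition}

For $X=(k_1,\dots,k_r)$, put $\Lambda^X=\bigotimes\Lambda^{k_i}\Z^N$. The objects of $\Tilt(GL_N)$ are the summands of finite sums of the modules $\Lambda^X\otimes\det^j$, $j\in\Z$ (see \cite{donkin,jantzen}). Let $\Web_N$ be the quotient of $\Sch_q$ by the ideal generated by the words with an entry greater than $N$. This is the integral form of the category of upward $gl_N$-webs of Cautis, Kamnitzer and Morrison \cite{ckm}. We quote the following from \cite[Theorems 3, 4]{brundan} and the discussion accompanying them; the parameter called $q$ there is our $v$.

\begin{theorem}[Brundan]\label{tbr}
Work over any field with a non-zero element $v$, and put $q=v^2$. In each weight, the algebra of $\Sch_q$ is quasi-hereditary for the dominance order on partitions. The kernel of its map to $\Web_N$ is the cell ideal of the partitions with first part greater than $N$. There is a fully faithful monoidal functor from $\Web_N$ to modules over Lusztig's quantum group $U_v(gl_N)$, taking $(k)$ to the $k$th quantum exterior power. It takes $b-q$ to $-v\check R$, where $\check R$ is the standard braiding of the vector representation, with eigenvalues $v$ and $-v^{-1}$. At $v=1$, it takes the symmetry of $(k)\otimes(l)$ to $(-1)^{kl}$ times the flip.
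\end{theorem}

We can now prove our main result.

\begin{theorem}\label{tmain}
For every $N\geq1$, the group $GL_N$ has an equivariant $E_4$-lift $\cT_N$. The objects $\Lambda^X$ are homotopy fixed, and the full monoidal subcategory of $h(\cT_N^{h\T})$ which they form is
$$\Web_N\otimes_{\Z[q^{\pm1}]}\Z[[q-1]].$$
The braiding of the vector representation is $q-b=v\check R$.
\end{theorem}

\begin{proof}
\emph{Step 1: removing the large exterior powers.} Take the idempotent complete stable envelope of $\cP$, and let $\cC$ be its idempotent complete Verdier quotient by the words with an entry greater than $N$. These words generate a $\T$-stable tensor ideal, so $\cC$ is an equivariant $E_4$-monoidal $ku$-linear category.

Fix a weight. Let $\mathbf H$ be the endomorphism $ku$-algebra in $\cP$ of the sum of all words of that weight with positive entries. Let $\epsilon$ be the projection to the words being removed. The endomorphism algebra of the same sum in $\cC$ is the cofiber $\mathbf Q$ of
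$$\mathbf H\epsilon\otimes_{\epsilon\mathbf H\epsilon}\epsilon\mathbf H\to\mathbf H.$$
It is connective. Since $\mathbf H$ is finite free, $\mathbf Q\otimes_{ku}\Z$ is the corresponding derived construction for $H=\pi_0\mathbf H$. Its homology is finitely generated in each degree.

Over a field, $H\epsilon H$ belongs to a heredity chain, by Theorem \ref{tbr} with $v=1$. For such an ideal, $H\epsilon\otimes^L_{\epsilon H\epsilon}\epsilon H\simeq H\epsilon H$ (see \cite{cps}). Thus $\mathbf Q\otimes_{ku}\Z$ is concentrated in degree $0$ after base change to any field. It is therefore a finite free abelian group in degree $0$. By connectivity, $\mathbf Q$ is finite free, with $\pi_0\mathbf Q=H/H\epsilon H$.

At $v=1$, the functor of Theorem \ref{tbr} is given by exterior multiplication and comultiplication, so it is defined over $\Z$. Morphism groups of tilting modules are free and commute with base change. Since the functor is fully faithful over every field, it identifies $\pi_0\Hom_\cC(X,Y)$ with $\Hom_{GL_N}(\Lambda^X,\Lambda^Y)$. Denote the object $\Sigma^{|X|}X$ of $\cC$ by $\Lambda^X$. The suspensions multiply the symmetry by $(-1)^{|X||Y|}$, so on these objects the identification is symmetric monoidal.

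\emph{Step 2: inverting the determinant.} Put $D=\Lambda^{(N)}$. Tensoring with $D$ is fully faithful on $\cC$, as we may check on $\pi_0$ for the generators. We invert $D$ as in \cite[Section 2.1]{robalo}. The $\infty$-category of left $\cC$-modules, in idempotent complete stable $ku$-linear categories, is $(fE_2\otimes E_1)$-monoidal with unit $\cC$ \cite[Section 4.8.5]{ha}. Right multiplication by $D$ is an endomorphism of the unit, and its tensor product with any module is the action of $D$. The modules on which $D$ acts invertibly therefore form a monoidal localization.

The endomorphisms of the localized unit form an equivariant $E_4$-algebra $\cC[D^{-1}]$ under $\cC$. Its underlying category is the localization of the module $\cC$. This localization is the colimit of
$$\cC\xrightarrow{\otimes D}\cC\xrightarrow{\otimes D}\cdots.$$
Indeed, the arrows are local equivalences, and $D$ acts on the colimit fully faithfully and essentially surjectively. In particular, $\cC\to\cC[D^{-1}]$ is fully faithful.

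Let $\cT_N\subset\cC[D^{-1}]$ consist of the summands of finite sums of the objects $\Lambda^X\otimes D^j$. By Step 1, it is an equivariant $E_4$-lift of $GL_N$.

\emph{Step 3: fixed points.} Proposition \ref{pfix} gives a monoidal functor
$$\Web_N\otimes\Z[[q-1]]\to h(\cT_N^{h\T}),\qquad X\mapsto\Lambda^X.$$
Every element of $\pi_0\Hom(\Lambda^X,\Lambda^Y)$ comes from $\Sch(X,Y)$, so it lifts to a fixed class. As before, the fixed morphisms then form a finite free $\Z[[q-1]]$-module, which reduces to $\pi_0\Hom(\Lambda^X,\Lambda^Y)$ modulo $q-1$. By Step 1, our functor is fully faithful modulo $q-1$. Its morphism modules are finitely generated in the source and free in the target, so it is fully faithful by Nakayama's lemma. The suspension changes the braiding $b-q$ to $q-b$.
\end{proof}

\section{Knots in $\R^5$}\label{sknot}

Let $\mathrm{Kn}_d$ be the space of \emph{long knots}: smooth embeddings $\gamma:[0,1]\to\R^{d-1}\times[0,1]$ which are standard near the ends and otherwise avoid the boundary. The circle acts on $\mathrm{Kn}_5$, with fixed set $\mathrm{Kn}_3$. Let $P_N$ be the $sl_N$ polynomial, normalized to be $1$ on the unknot, with skein relation
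$$v^NP_N(L_+)-v^{-N}P_N(L_-)=(v-v^{-1})P_N(L_0).$$
On knots, it takes values in $\Z[q^{\pm1}]$. For $N=2$, it is the Jones polynomial. We orient $\R^3$ so that the braiding of Theorem \ref{tmain} is the positive crossing.

\begin{theorem}\label{tknot}
There is a class $J_N\in ku^0(E\T\times_\T\mathrm{Kn}_5)$ whose restriction to every classical knot $\gamma\in\mathrm{Kn}_3$ is
$$P_N(\gamma)\in\Z[[q-1]]=ku^0(B\T).$$
\end{theorem}

\begin{proof}
Let $\mathrm{Bord}(\R^n)$ be the $E_n$-monoidal $\infty$-category whose morphisms are tangles in $\R^n\times[0,1]$ with a null-homotopy of the Gauss map. The main theorem of \cite{af} says that, for a rigid $E_n$-monoidal $\infty$-category, evaluation at a point is an equivalence from the space of $E_n$-monoidal functors out of $\mathrm{Bord}(\R^n)$ to the space of objects.

The category $\cT_N$ is rigid, since its homotopy category is. Rotation acts on $\mathrm{Bord}(\R^4)$, compatibly with its action on $E_4$, and fixes the generating point at the origin. The evaluation equivalence is therefore equivariant. So the fixed object $V=\Lambda^{(1)}$ determines an equivariant functor $\mathrm{Bord}(\R^4)\to\cT_N$.

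A long knot has a canonical null-homotopy of its Gauss map. Namely, the direction of $\gamma(t)-\gamma(s)$ extends continuously to the triangle $0\leq s\leq t\leq1$. On the diagonal it is the Gauss map, and the other two sides map to the open upper hemisphere, which we contract to its pole. All of this commutes with rotation. We obtain an equivariant map
$$\mathrm{Kn}_5\to\Omega^\infty\End(V)=\Omega^\infty ku,$$
where the action on $ku$ is trivial. This is $J_N$.

The functor restricts to an $E_2$-monoidal functor $\mathrm{Bord}(\R^2)\to\cT_N^{h\T}$. Thus the restriction of $J_N$ to $\gamma$ is the Reshetikhin--Turaev invariant of $\gamma$ for the object $V$ of $h(\cT_N^{h\T})$. To compute it, embed $\Z[[q-1]]$ in $\Q((v-1))$. Theorems \ref{tbr} and \ref{tmain} identify the monoidal category of the objects $\Lambda^X\otimes D^j$ with a category of $U_v(gl_N)$-modules. The braiding of objects of weights $k,l$ is $v^{kl}$ times the standard one. This holds for $V$, and follows in general because $\Lambda^X$ is now a summand of a tensor power of $V$. The extra factor multiplies the invariant by $v^f$, where $f$ is the framing number.

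It remains to see that our null-homotopy gives the zero framing. Its framing number is an isotopy invariant. Under a change from a negative to a positive crossing, it jumps by a universal constant, since both the self-linking number and the degree of the secant map do. Changing the crossing of a small kink shows that this constant is zero. Every knot therefore has the framing number of the straight line, which is zero.
\end{proof}

\section{Obstructions. The level of a lift}\label{sobs}

\subsection{The infinitesimal braiding}

Let $\cT$ be any $E_4$-lift of $G$. No circle action is assumed. For objects $X,Y$, their products are parametrized by $E_4(2)\simeq S^3$. The clutching class of this family has the form
$$\beta\,t_{X,Y}\in\pi_2\End(X\otimes Y),\qquad t_{X,Y}\in\End_G(X\otimes Y),$$
where $\beta$ is the Bott element. The endomorphisms $t_{X,Y}$ are natural. Doubling the first point takes the generator of $\pi_3E_4(2)$ to the sum of the classes of the pairs $(1,3)$ and $(2,3)$ in $\pi_3E_4(3)$. Hence $t_{X\otimes Y,Z}=t_{X,Z}+t_{Y,Z}$, and similarly in the second variable. Over $\Q$, every representation is a summand of a tilting module. By Tannaka duality, the $t_{X,Y}$ are given by an element $t\in(\mathfrak g_\Q\otimes\mathfrak g_\Q)^G$.

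Regard the Cartan component of $t$ as a bilinear form $t_0$ on weights. The \emph{level} of $\cT$ at a root $\alpha$ is $\ell_\alpha=t_0(\alpha,\alpha)/2$. If $[e_\alpha,e_{-\alpha}]=\alpha^\vee$, invariance gives
\begin{equation}\label{et}
t=t_0+\sum_\alpha\ell_\alpha\,e_\alpha\otimes e_{-\alpha},\qquad
t_0(\lambda,\alpha)=t_0(\alpha,\lambda)=\ell_\alpha\langle\lambda,\alpha^\vee\rangle.
\end{equation}

\begin{theorem}\label{tlevel}
Suppose that the derived group of $G$ is simply connected. Then the level of an $E_4$-lift of $G$ at any simple root is an integer prime to $6$.
\end{theorem}

\begin{corollary}
If such a group $G$ has an $E_4$-lift, it is simply laced. If it has an $E_5$-lift, it is a torus. In particular, for $N\geq2$ and $n\geq3$, the group $GL_N$ has an $E_n$-lift if and only if $n\leq4$.
\end{corollary}

\begin{proof}
The form $t_0$ is Weyl invariant, so the levels at adjacent simple roots of different lengths have ratio $2$ or $3$. For an $E_5$-lift, $t=0$, because $E_4(2)\to E_5(2)$ is null-homotopic. The existence statement is Theorem \ref{tmain}.
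\end{proof}

\subsection{Proof of Theorem \ref{tlevel}}

Fix a simple root $\alpha$ and a prime $p\in\{2,3\}$, and write $\ell=\ell_\alpha$. Let $F$ be the space of ordered configurations of $p$ points in $\R^4$, and put $B=F/\Sigma_p$. Recall that $F$ is $2$-connected, and that its cohomology is free and lies in degrees divisible by $3$. The group $H^3(F)$ has a basis $\omega_{ij}=\omega_{ji}$, which $\Sigma_p$ permutes.

\emph{Step 1: two weight spaces.} By our hypothesis, there is a dominant weight $\lambda$ with $\langle\lambda,\alpha^\vee\rangle=1$. Choose a tilting module $V$ whose weights are $\leq\lambda$, and with $V_\lambda$ of rank one. Then $V_{\lambda-\alpha}$ also has rank one. Put $\nu=p\lambda$. In $V^{\otimes p}$, the weight space of $\nu$ is $\Z$, and that of $\nu-\alpha$ is the permutation module $L=\Z^p$. The operators $e_{-\alpha}$ and $e_\alpha$ give the diagonal and the sum
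\begin{equation}\label{eef}
\Z\to L\to\Z.
\end{equation}

We lift this diagram to $ku$. Let $W$ be the sum of $V^{\otimes p}$ and of one tilting module of each dominant highest weight $\leq\nu$. It is a full tilting module for the generalized Schur algebra of these weights. It is therefore also a tilting module over $H=\End_G(W)$ \cite[Theorem 1.5]{miy}, so
$$\Ext^i_H(W,W)=0\quad\text{for }i>0.$$
The weight spaces $W_\mu$ are $H$-summands of $W$, and the operators $e_{\pm\alpha}$ are $H$-linear.

The ring spectrum $\mathbf H=\End_\cT(W)$ has homotopy $H[\beta]$. The obstructions to realizing $W_\mu[\beta]$ as the homotopy of an $\mathbf H$-module lie in its higher self-extensions \cite{sagave}, so they vanish. By the universal coefficient spectral sequence, $H$-linear maps between weight spaces lift, uniquely up to homotopy. In particular, the relation $e_\alpha e_{-\alpha}=p$ on $W_\nu$ lifts.

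An $\mathbf H$-module is a $ku$-linear functor on the summands of $W$. Apply the two lifted weight spaces to the family $V^{\otimes p}$ over $B$, and tensor with the inverse of the resulting local system of rank one. We obtain maps of local systems of $ku$-modules on $B$
\begin{equation}\label{eloc}
ku\to E\to ku
\end{equation}
which induce \eqref{eef} on $\pi_0$, and whose composite is multiplication by $p$.

\emph{Step 2: comparison with a covering.} Let $\pi:\tilde B=F/\Sigma_{p-1}\to B$ be the $p$-fold covering. The local systems $E$ and $\pi_*ku$ both have $\pi_0=L$. The higher homotopy groups of $BGL_p(ku)$ are copies of $\End L$ in degrees $3,5,7,\dots$. The first obstruction to an equivalence between the two local systems is thus a class $\kappa\in H^3(B;\End L)$. On the sphere dual to $\omega_{ij}$, its value is the action of $t_{ij}-t_0(\lambda,\lambda)$ on $L$. By \eqref{et}, this is
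$$\ell\,(s_{ij}-1),$$
where $s_{ij}$ is the transposition. In particular, $\ell$ is an integer.

Suppose that $p$ divides $\ell$. Choose an associative $ku$-algebra structure on $k=ku/p$ \cite{angeltveit}. The $\F_p[\Sigma_p]$-module $L/p$ is projective, and hence so is its tensor product with any module. Therefore
$$H^i(B;\End(L/p))=\big(H^i(F)\otimes\End(L/p)\big)^{\Sigma_p}.$$
This shows that $\kappa$ vanishes modulo $p$, and that the next obstruction group, with $i=5$, is zero. Thus on the $6$-skeleton $B'$ of $B$, there is an equivalence of local systems of $k$-modules $k\otimes_{ku}E\simeq\pi_*k$ which is the identity on $\pi_0$.

The two maps in \eqref{eloc} now become classes in $k^0(\pi^{-1}B')$ which restrict to $1$ at a point. Their composite is the transfer of their product, and it is zero. Since $H^2(\tilde B;\F_p)=H^4(\tilde B;\F_p)=0$, both classes equal $1$ on the $4$-skeleton. We conclude that
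\begin{equation}\label{etr}
\operatorname{tr}_\pi(1)=0\quad\text{in }k^0\text{ of the $4$-skeleton of }B.
\end{equation}

\emph{Step 3: the transfer is not zero.} The class $\operatorname{tr}_\pi(1)$ is pulled back from $B\Sigma_p$. On $B\Z/p$, it is the divided $p$-series
$$[p](x)/x\equiv\beta^{p-1}x^{p-1}\pmod p.$$
Its leading term in the Atiyah--Hirzebruch spectral sequence of $B\Sigma_p$ is therefore a non-zero element of $H^{2p-2}(B\Sigma_p;\F_p)$. The first possible differential for $k$ is $d_{2p-1}$, so no differential reaches this filtration, on any space. To contradict \eqref{etr}, it suffices to show that
$$H^{2p-2}(B\Sigma_p;\F_p)\to H^{2p-2}(B;\F_p)$$
is injective. For $p=2$, this holds because $F$ is $2$-connected. For $p=3$, the kernel is the transgression of $H^3(F;\F_3)^{\Sigma_3}$. That group is spanned by the sum of the translates of $\omega_{12}$. This class comes from $B$ by the transfer, so its transgression vanishes.

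Hence $p$ does not divide $\ell$. \qed

\medskip
\noindent{\bf Comment:} The coefficients matter. A flat $E_4$-monoidal lift over the sphere or over $ko$ would give a lift over $ku$ with $t=0$, since $\pi_2$ of these rings is finite. The center of $G$ matters as well. For $SL_2$, the endomorphism $t$ acts on the highest weight line of $V\otimes V$ by $\ell/2$, which must be an integer. So $SL_2$, unlike $GL_2$, has no $E_4$-lift. We expect that every simply laced root system is that of a reductive group which has one.

\end{document}
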